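# A Lubin–Tate lemma for power operations on Morava E-theory at every height

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhu gave one explicit presentation of the total power operation on Morava E-theory of height 2. We prove that at every height the total power operation is characterized, up to change of coordinates, by its leading terms, the Frobenius congruence and a single norm equation. This gives an explicit integral recursion for the operation at all heights and primes, in which no formal group appears. At height 2 we obtain infinitely many closed presentations. Zhu's is one of them, and another is given by the trinomial $\alpha^{p+1}-h\alpha+p$. We deduce explicit integral equations at every level $p^m$.

## 1. Introduction

### 1.1 Setting and previous results

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with residue field $\mathbb F_q$. Let $\pi$ be any uniformizer, and let $n\ge2$. Let $G_0$ be the standard formal $\mathcal O$-module law over $\mathbb F_q$ with $[\pi](z)=z^{q^n}$. Let $G$ be a universal deformation of $G_0$ over
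$$A=\mathcal O[[u_1,\dots,u_{n-1}]].$$
Let $A_1$ be the finite $A$-algebra that carries the universal submodule of order $q$ (see §3). Dividing by this submodule gives a ring map $t:A\to A_1$ and an isogeny $f:G\to t_*G$ lifting $z^q$.

When $\mathcal O=\mathbb Z_p$, let $E$ be the Morava E-theory of $G_0$, and let $A_m$ classify the subgroups of $G$ of order $p^m$. Then $A=E^0$ and $A_m=E^0(B\Sigma_{p^m})/I$, where $I$ is the transfer ideal [S2]. The map $t$ is the total power operation, and $f'(0)$ gives the operation on $\tilde E^0(S^2)$ [AHS, R2]. The case of any height $n$ formal group over $\overline{\mathbb F}_p$ follows by extending scalars to $W(\overline{\mathbb F}_p)$, on which $t$ acts by Frobenius.

The known presentations are at height 2.

* Rezk treated $p=2$ [R1], and Zhu treated $p=3$ [Z1].
* The rings $A_m$ and the Dyer–Lashof algebra are known modulo $p$ for all $p$ [KM, R3].
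* For all $p$, the main theorems of Zhu [Z2] state that $A_1=A[\alpha]/(w)$, where
$$w=(\alpha-p)(\alpha+(-1)^p)^p-(h-p^2+(-1)^p)\alpha ,\tag{1}$$
and that $t(h)$ is the image of $h$ under $\alpha\mapsto(-1)^{p-1}p/\alpha$.

Zhu's is the best uniform result I know, and it is the one used in later work such as [W]. At any height one can in principle compute $t$ from a formal group law [Lu] or from the period map [GH]. But I know of no presentation above height 2; compare [BS, §1] and [Li, §1].

### 1.2 Results at every height

Put $u_0=\pi$ and $u_n=1$. Let $v$ be the Gauss valuation on $\mathcal O[\pi^{-1},u_1^{\pm1},\dots,u_{n-1}^{\pm1}]$ with $v(u_i)=n-i$ for $0\le i\le n$. Let $K$ be the completion of this ring. Let $R\subset K$ be the closure of $\mathcal O[u_1^{\pm1},u_2,\dots,u_{n-1}]$. Then $A\subset R\subset K$. Write $b\sim c$ if $v(b-c)>v(c)$.

The elements $x_j=u_j/u_{j+1}$, for $0\le j<n$, have valuation 1 and product $\pi$. Let $\Pi$ be the automorphism of $K$ that sends $x_j$ to $x_{j+1}$, with indices modulo $n$.

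**Definition.** Let $r_1,\dots,r_n\in R$ satisfy $r_i\sim u_i$. The associated *Frobenius pair* $(\psi,\lambda)$ consists of the element $\lambda$ and the continuous $\mathcal O$-algebra automorphism $\psi$ of $K$ given by
$$\lambda=\pi/r_1,\qquad \psi(u_i)=u_i^q+\lambda r_{i+1}\quad(1\le i<n).$$
The pair is *geometric* if, for some universal deformation $G$ over $A$, there is an $A$-algebra isomorphism $A_1\cong A[\lambda]\subset R$ that carries $t$ to $\psi|_A$ and $f'(0)$ to $\lambda$.

Thus a geometric pair is a presentation of the total power operation.

**Theorem A.** *A Frobenius pair is geometric if and only if*
$$\lambda\cdot\psi(\lambda)\cdots\psi^{n-1}(\lambda)=\pi.$$

Define the *defect* of a pair to be
$$\delta=\frac{\pi}{\lambda\,\psi(\lambda)\cdots\psi^{n-1}(\lambda)}-1 .$$
It always has positive valuation. For $a\in\mathbb Z^n$ put $x^a=\prod x_j^{a_j}$, and let $[c]$ denote the Teichmüller lift of $c\in\mathbb F_q$.

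**Theorem B.** *Start from any Frobenius pair, for instance $r_i=u_i$, and perform the following step for $d=1,2,3,\dots$.*

> *For each nonzero term $[c]x^a$ of valuation $d$ in $\delta$, take the least $i\in\{1,\dots,n\}$ with $u_i\,\Pi^i(x^a)\in R$, and subtract $[c]\,u_i\,\Pi^i(x^a)$ from $r_i$.*

*Such an $i$ always exists. After step $d$ we have $v(\delta)>d$. The process converges to a geometric pair.*

Each step is a finite computation with Laurent polynomials. Section 4 explains how to read off $A_1$ and the Dyer–Lashof algebra. For $n\ge3$ the result is a convergent recursion, and I do not claim a closed formula.

### 1.3 Closed formulas at height 2

Let $n=2$. Put $B=\mathcal O[[x,y]]/(xy-\pi)$, and let $b\mapsto\tilde b$ be the involution that exchanges $x$ and $y$. The abstract isomorphism $A_1\cong B$ goes back to Deligne and Rapoport [DR]. The problem is to identify the two maps from $A$.

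**Theorem C.** *Let $h\in B$ be any element with $h\equiv y \bmod (x,y)^2$ and $\tilde h\equiv h^q \bmod x$. Then, for a suitable universal deformation,*
$$A=\mathcal O[[h]],\qquad A_1=B,\qquad t(h)=\tilde h,\qquad f'(0)=x.$$
*In particular, each of the following is a presentation.*

1. *For any monic $P\in\mathcal O[\alpha]$ with $P\equiv\alpha^q \bmod \pi$,*
$$A_1=\mathcal O[[h]][\alpha]/(\alpha P(\alpha)-h\alpha+\pi),\qquad t(h)=\alpha+P\big(h-P(\alpha)\big).$$
2. *For $q$ odd and any symmetric $\Xi\in\mathcal O[[X,Y]]$ with $\Xi\equiv(X-Y^q)(Y-X^q)\bmod\pi$ and $\Xi(0,0)=-\pi$,*
$$A=\mathcal O[[X]],\qquad A_1=\mathcal O[[X,Y]]/(\Xi),\qquad t(X)=Y.$$

Zhu's polynomial (1) has the form in part 1, with $\pi=(-1)^{p-1}p$. Our proof does not use his. The simplest choice in part 1 is
$$\alpha^{q+1}-h\alpha+\pi=0,\qquad t(h)=\alpha+(h-\alpha^q)^q.\tag{2}$$
In equal characteristic these are the classical equations for isogenies of rank 2 Drinfeld modules (compare [Dr, El]). For $\mathcal O=\mathbb Z_2$ and $\pi=-2$ they are Rezk's equations [R1]. Theorem C says that they hold exactly over every $p$-adic field.

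The next two theorems use the coordinates (2).

**Theorem D (all levels).**

1. *Let $\mathcal O=\mathbb Z_p$. Put $s_0=2$, $s_1=XY-\pi-\pi^p$ and $s_{j+1}=s_1s_j-\pi^{p+1}s_{j-1}$. Define*
$$\Phi_0=Y-X,\qquad \Phi_1=X^{p+1}+Y^{p+1}-s_1-\sum_{j=0}^p\binom{p+1}{j+1}\pi^{p-j}s_j,$$
$$\Phi_{m+1}=\operatorname{Res}_Z\big(\Phi_m(X,Z),\Phi_1(Z,Y)\big)\big/\Phi_{m-1}^{\,p}.$$
*Then $\Phi_m\in\mathbb Z[\pi][X,Y]$ and $A_m=\mathbb Z_p[[X]][Y]/(\Phi_m)$ for all $m$. Here $X$ and $Y$ are the values of $h$ on the source and target of the universal isogeny.*

2. *For any $\mathcal O$ and $m\ge1$, put $S_i=\sum_{k=0}^{q-1}x_{i+1}^ky_i^{q-1-k}$ and*
$$T_m=\mathcal O[[x_1,y_1,\dots,x_m,y_m]]\big/\big(x_1y_1-\pi,\ \ x_i-x_{i+1}S_i,\ \ y_{i+1}-y_iS_i\ \ (1\le i<m)\big).$$
*Regard $T_m$ as an $A$-algebra by $h=y_1+x_1^q$. Then $T_m$ is regular, and it is the Lubin–Tate ring of level $\Gamma_0(\pi^m)$. That is, it is the normalization of $A$ in the generic cover that classifies submodules isomorphic to $\mathcal O/\pi^m$.*

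**Theorem E.** *Let $\mathcal O=\mathbb Z_p$. The height 2 Dyer–Lashof algebra is generated over $\mathbb Z_p[[h]]$, with $\mathbb Z_p$ central, by $Q_0,\dots,Q_p$. The following relations, for $1\le k\le p$, give a presentation:*
$$Q_0h=\sum_{j=0}^p\pi^jh^{p-j}Q_j-\pi Q_p,\qquad 
Q_kh=Q_{k-1}+\delta_{k1}hQ_p-\sum_{j=0}^{k-1}\pi^{p-k+j}h^{k-1-j}Q_j,$$
$$\sum_{j=0}^{p-k}\pi^jQ_{k+j}Q_j=\sum_{\substack{0\le i,j\le p\\ j-i>p-k}}\pi^{p-k+i}\,h^{j-i+k-p-1}\,Q_iQ_j .$$
*Here $\delta_{k1}$ is the Kronecker delta. With $\Delta_m=\sum_{i+j=m}Q_i(z)Q_j(z')$, the Cartan formulas are*
$$Q_0(zz')=\Delta_0-\pi\Delta_{p+1},\qquad Q_k(zz')=\Delta_k+h\Delta_{p+k}-\pi\Delta_{p+k+1}.$$

For $p=2$ and $\pi=-2$, these are the relations of [R1].

**Sources of the method.** The successive approximation is modeled on the lemma of Lubin and Tate [LT1]. That lemma shows that all series $\pi z+\cdots$ congruent to $z^q$ are conjugate. The automorphism $\Pi$ describes isogenies on the Gross–Hopkins period space $\mathbb P^{n-1}$ [GH]. Lemma 3 below is an integral variant of the vanishing of $H^1(\mathbb P^{n-1},\mathcal O(1))$. The period map itself is not used.

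## 2. Rigidity of Frobenius pairs

This section does not involve formal groups.

### 2.1 Preliminaries

Every element of $K$ is uniquely a convergent sum $\sum[c_a]x^a$. A bar denotes the associated graded object for $v$, so $\bar K=\mathbb F_q[x_0^{\pm1},\dots,x_{n-1}^{\pm1}]$. Since $x^a=\pi^{a_0}\prod_{i=1}^{n-1}u_i^{a_i-a_{i-1}}$, we have
$$x^a\in A\iff 0\le a_0\le\dots\le a_{n-1},\qquad x^a\in R\iff 0\le a_0\ \text{ and }\ a_1\le\dots\le a_{n-1}.\tag{3}$$
These monomials span $\bar A$ and $\bar R$, respectively.

A substitution $u_i\mapsto u_i'$ with $u'_i\sim u_i$ induces the identity on $\bar K$. By completeness it is an isometric automorphism of $K$. If all the $u_i'$ lie in $A$, or all lie in $R$, it restricts to an automorphism of that ring for the same reason. In a Frobenius pair we have $\psi(u_i)\sim x_0u_{i+1}=\Pi(u_i)$, so $\psi$ is an isometric automorphism of $K$.

Let $M=Ke$ be a free module of rank one, with $v(e)=0$. Define $w_i\in M$ for all $i\in\mathbb Z$ by
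$$w_i=u_ie\quad(0\le i\le n),\qquad w_{i+n}=\pi^{-1}w_i.$$
Then $v(w_i)=n-i$.

By an automorphism of $M$ we mean an additive bijection that is semilinear over a continuous $\mathcal O$-algebra automorphism of $K$. We use the same letter for both maps. Extend $\Pi$ to $M$ by $\Pi e=e/x_0$. Then $\Pi w_i=w_{i+1}$, and $\Pi^n=\pi^{-1}$ on $M$.

Let $\mathcal G$ be the group of automorphisms $g$ with $gm\sim m$ for all $m\neq0$. Given any $m_i\sim w_i$ for $1\le i\le n$, there is a unique $g\in\mathcal G$ with $gw_i=m_i$. The group $\mathcal G$ is normalized by $\Pi$.

For $g,g'\in\mathcal G\Pi^k$ and $d\ge1$, write $g\equiv_d g'$ if
$$v(g'm-gm)\ge v(gm)+d\quad\text{for all }m\in M.\tag{4}$$
This always holds for $d=1$, and it is preserved by composition on either side.

It suffices to check (4) on elements $m_i\sim w_i$ for $n$ consecutive indices $i$. Indeed, (4) then holds for scalar multiples of Laurent monomials of total degree one in the $m_i$. Every $m$ is a convergent sum of such terms, each of valuation at least $v(m)$.

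For $\psi\in\mathcal G\Pi$, define $\lambda$ by $\psi e=e/\lambda$, and define $\delta(\psi)$ as in §1.2. Then
$$\delta(\psi)e=(\psi^n-\pi^{-1})w_0.\tag{5}$$
In this way Frobenius pairs are exactly the elements $\psi\in\mathcal G\Pi$ with
$$\lambda\in\pi R,\qquad \psi(u_i)\in u_i^q+\pi R\quad(1\le i<n).\tag{6}$$
To see that (6) suffices, note that it makes $\lambda/\pi\sim u_1^{-1}$ a unit of $R$. So the elements $r_1=\pi/\lambda$ and $r_{i+1}=(\psi(u_i)-u_i^q)/\lambda$ lie in $R$, and $r_i\sim u_i$. In terms of the $r_i$,
$$\psi w_0=r_1e,\qquad \psi w_i=r_{i+1}e+\pi^{-1}u_i^qr_1e\quad(1\le i<n).\tag{7}$$

Let $\mathcal H\subset\mathcal G$ consist of those $\gamma$ with $\gamma w_i\in Ae$ for $1\le i\le n$. Such a $\gamma$ restricts to automorphisms of $A$ and of $R$, and $\gamma e=\varepsilon e$ with $\varepsilon\in A^\times$. Hence $\mathcal H$ is a group.

**Lemma 1.** *If $\psi$ is a Frobenius pair and $\gamma\in\mathcal H$, then $\psi'=\gamma^{-1}\psi\gamma$ is a Frobenius pair, with $\lambda'=\gamma^{-1}(\lambda\varepsilon/\psi(\varepsilon))$.*

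*Proof.* By (6) and continuity, $\psi(b)\in b^q+\pi R$ for all $b\in A$. This property is preserved by conjugation by $\gamma$. The formula for $\lambda'$ follows by evaluating $\psi'$ on $e$, and it shows that $\lambda'\in\pi R$. ∎

### 2.2 Linearization

Suppose $\psi,\psi'\in\mathcal G\Pi$ and $\psi\equiv_d\psi'$. For $1\le i\le n$, let $c_i=c_i(\psi,\psi')$ be the class of $(\psi'-\psi)w_{i-1}$ in degree $n-i+d$ of $\bar M$. All the $c_i$ vanish if and only if $\psi\equiv_{d+1}\psi'$.

**Lemma 2.**

(a) *Frobenius pairs satisfy $\psi\equiv_d\psi'$ if and only if $v(r_i'-r_i)\ge n-i+d$ for all $i$. In that case $c_i$ is the class of $(r_i'-r_i)e$, so $c_i\in\bar Re$.*

(b) *If $\psi\equiv_d\psi'$ in $\mathcal G\Pi$, then $(\delta(\psi')-\delta(\psi))e$ has valuation at least $d$. Its class in degree $d$ is $\sum_{i=1}^n\Pi^{n-i}c_i$.*

(c) *Let $\gamma\in\mathcal G$ with $\gamma\equiv_d1$. Let $\eta_i$ be the class of $(\gamma-1)w_i$ in degree $n-i+d$, so that $\eta_0=\pi\eta_n$. Then $c_i(\psi,\gamma^{-1}\psi\gamma)=\Pi\eta_{i-1}-\eta_i$.*

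(d) *The condition $v(\delta(\psi))\ge d$ is invariant under conjugation by $\mathcal G$. When it holds, the class of $\delta(\psi)$ in degree $d$ is also invariant.*

*Proof.* (a) Use (7). If $v(r_1'-r_1)\ge n-1+d$, then $\pi^{-1}u_i^q(r_1'-r_1)$ has valuation at least $q(n-i)-1+d$. This exceeds $n-(i+1)+d$, so the term does not contribute.

(b) By (5), the element in question is
$$\sum_{i=1}^n\psi'^{\,n-i}(\psi'-\psi)\psi^{i-1}w_0 .$$
The additive map $\psi'-\psi$ raises valuations by at least $d-1$, and $\psi^{i-1}w_0\sim w_{i-1}$. So the $i$-th summand has class $\Pi^{n-i}c_i$.

(c) Apply the identity $\gamma^{-1}\psi\gamma-\psi=\gamma^{-1}\big(\psi(\gamma-1)-(\gamma-1)\psi\big)$ to $w_{i-1}$.

(d) Suppose $v(\delta)\ge d$. We have $\psi^iw_0\sim w_i$ and $(\psi^n-\pi^{-1})\psi^iw_0=\psi^i(\delta e)$. Testing (4) on the elements $\psi^iw_0$ gives $\psi^n\equiv_d\pi^{-1}$. Thus $\psi^n-\pi^{-1}$ raises valuations by at least $d-n$. Since $\gamma w_0\sim w_0$, the element $\gamma^{-1}(\psi^n-\pi^{-1})\gamma w_0$ agrees with $\delta e$ modulo terms of valuation greater than $d$. ∎

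### 2.3 The key exactness statement

For $0\le j<n$, put $V_j=\Pi^j(\bar Ae)$ and $W_j=\Pi^j(\bar Re)$.

**Lemma 3.** *Let $C_j\in W_j$, for $0\le j<n$, be homogeneous of degree $d\ge1$ with $\sum C_j=0$. Then there are $L_j\in V_j$ of degree $d$ with $C_j=L_{j+1}-L_j$, where $L_n=L_0$.*

*Proof.* All these spaces are spanned by monomials. So we may assume that the $C_j$ are multiples of a single $x^ae$, with $\sum a_i=d$. Extend $a$ to all integer indices by $a_{i+n}=a_i+1$, and put
$$D=\{i\in\mathbb Z/n:\ a_{i-1}>a_i\}.$$
The exponent vector of $\Pi^{-j}(x^ae)$ is $(a_j,\dots,a_{j+n-1})$. So (3) gives
$$x^ae\in V_j\iff a_j\ge0\text{ and }D\subset\{j\},\qquad x^ae\in W_j\iff a_j\ge0\text{ and }D\subset\{j,j+1\}.$$

*Case $D=\emptyset$.* Here $a_0\le\dots\le a_{n-1}\le a_0+1$. Since $d\ge1$, we get $a_0\ge0$. Thus $x^ae$ lies in every $V_j$, and we take $L_j=C_0+\dots+C_{j-1}$.

*Case $D=\{i\}$, with $0\le i<n$.* Only $C_{i-1}$ and $C_i$ can be nonzero (indices modulo $n$), and $C_{i-1}=-C_i$. If they are nonzero, then $x^ae\in W_i$. Hence $a_i\ge0$, and so $x^ae\in V_i$. Take $L_i=C_{i-1}$ and all other $L_j=0$.

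*Case $|D|\ge2$.* Since $a_n>a_0$, we have $D\ne\mathbb Z/n$, so $n\ge3$. Then at most one $j$ satisfies $D\subset\{j,j+1\}$. Hence all the $C_j$ vanish. ∎

**Proposition 4.** *Let $1\le N\le\infty$, and let $\psi,\psi'$ be Frobenius pairs whose defects have valuation at least $N$. Then $\gamma^{-1}\psi\gamma\equiv_N\psi'$ for some $\gamma\in\mathcal H$. For $N=\infty$ this means equality.*

*Proof.* Suppose $\psi\equiv_d\psi'$ with $d<N$. By Lemma 2(a,b), the elements $C_j=\Pi^jc_{n-j}$ lie in $W_j$ and have sum zero. Choose $L_j$ as in Lemma 3, and put $\eta_{n-j}=\Pi^{-j}L_j$ for $0\le j\le n$. Then
$$\eta_i\in\bar Ae,\qquad \eta_0=\pi\eta_n,\qquad c_i=\Pi\eta_{i-1}-\eta_i.$$
Lift $\eta_1,\dots,\eta_n$ to elements $\hat\eta_i\in Ae$. Define $\gamma_d\in\mathcal H$ by $\gamma_dw_i=w_i+\hat\eta_i$. Then $\gamma_d\equiv_d1$, and Lemma 2(c) gives $\gamma_d^{-1}\psi\gamma_d\equiv_{d+1}\psi'$.

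By Lemmas 1 and 2(d), this conjugate satisfies the same hypotheses as $\psi$. So we can iterate, starting from $d=1$. If $N=\infty$, the product $\gamma_1\gamma_2\cdots$ converges in $\mathcal H$ because $\gamma_d\equiv_d1$. ∎

## 3. The Lubin–Tate correspondence

We use two standard facts. Throughout, $S$ is a complete noetherian local $\mathcal O$-algebra.

**(F1)** [LT2; Dr, §4; GH, §12] For each deformation $G'$ of $G_0$ over $S$, there is a unique pair consisting of a local $\mathcal O$-algebra map $\theta:A\to S$ and an isomorphism $G'\to\theta_*G$ that reduces to the identity. Homomorphisms between deformations are determined by their reductions. One can choose $G$ so that $[\zeta](z)=\zeta z$ for $\zeta\in\mu_{q-1}$ and $u_i$ is the coefficient of $z^{q^i}$ in $[\pi](z)$. We call such a $G$ *standard*.

**(F2)** [Lu; Dr, §4] Let $S$ be a domain of characteristic zero, and let $H$ be a finite submodule of $G'(\mathfrak m_S)$. Then $f_H(z)=\prod_{b\in H}(z+_{G'}b)$ is an isogeny onto a formal $\mathcal O$-module law $G'/H$. A homomorphism that kills the kernel of an isogeny factors uniquely through that isogeny.

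We recall the construction of $A_1$. The ring $A'=A[[\tau]]/([\pi](\tau)/\tau)$ is finite free over $A$. Its maximal ideal is $(\tau,u_1,\dots,u_{n-1})$, so it is regular and hence a domain. The point $\tau$ generates a submodule $H$ of order $q$. The ring $A_1$ is the ring of invariants of $\mu_{q-1}$, acting by $\tau\mapsto[\zeta](\tau)$.

The series $f_H$ and the law $G/H$ are invariant, so they are defined over $A_1$. They reduce to $z^q$ and $G_0$. Now (F1) gives $t$ and $f:G\to t_*G$, and (F2) gives $\hat f:t_*G\to G$ with
$$\hat f\circ f=[\pi]_G,\qquad f\circ\hat f=[\pi]_{t_*G}.\tag{8}$$

For standard $G$, write $[\pi](z)=z\,g(z^{q-1})$. Then $A_1=A[[Z]]/(g(Z))$ with $Z=\tau^{q-1}$. This ring is free over $A$ of rank $(q^n-1)/(q-1)$, and $f'(0)$ is a unit multiple of $Z$. Hence $f'(0)$ generates $A_1$ as an $A$-algebra. By (F1), this last statement holds for every universal deformation.

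**Lemma 5.** *Let $b_j$ be the coefficient of $z^{q^j}$ in a homomorphism of formal $\mathcal O$-module laws. Then all its coefficients of degree less than $q^i$ lie in $(\pi,b_0,\dots,b_{i-1})$.*

*Proof.* Work modulo this ideal, and let $cz^k$ be the lowest nonzero term. Then $c((y+z)^k-y^k-z^k)=0$, and $c(\zeta^k-\zeta)=0$ for all $\zeta\in\mathbb F_q$. So $k$ is a power of $q$. Hence $k\ge q^i$. ∎

**Proposition 6.** *A geometric Frobenius pair exists.*

*Proof.* Take $G$ standard, and put $\lambda=f'(0)$.

*Step 1: embedding $A_1$ in $R$.* This amounts to choosing the canonical subgroup. Write $g=\pi+u_1Z+\sum_{k\ge2}g_kZ^k$. For $k\ge2$ we have $1+k(q-1)<q^k$. So Lemma 5 gives $v(g_k)\ge n-k+1$, an inequality that is trivial for $k>n$.

Substituting $Z=-x_0T$, with $x_0=\pi/u_1$, turns $g(Z)=0$ into
$$T=1+\sum_{k\ge2}(-1)^kg_k\pi^{k-1}u_1^{-k}T^k .$$
The coefficients in the sum lie in $R$. Their valuations are positive and tend to infinity. So iteration gives a solution $T\in R$ with $T\sim1$. We obtain an $A$-algebra map $A_1\to R$ under which $\lambda\in\pi R$ and $v(\lambda)=1$.

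The maximal ideal $\mathfrak m_1$ of $A_1$ is $(Z,u_1,\dots,u_{n-1})$. So every element of $A_1$ is a power series in these generators with Teichmüller coefficients. Their initial forms $-x_0,u_1,\dots,u_{n-1}$ are algebraically independent in $\bar K$. Hence the map is injective.

*Step 2: the Frobenius congruence.* We have $A_1/(Z)=A/\pi$. Over this ring $f_H=z^q$, so $G/H$ is the Frobenius twist of $G$. By (F1), $t(u_i)\equiv u_i^q \bmod Z$. Therefore $t(u_i)\in u_i^q+\pi R$.

*Step 3: the leading terms.* Let $b_i$ be the coefficient of $z^{q^i}$ in $\hat f$. By (8), $\lambda b_0=\pi$ and $b_{n-1}\equiv1\bmod\mathfrak m_1$. For $1\le i<n$, put $J_i=(b_0,\dots,b_{i-1})$. This ideal contains $\pi$. By Lemma 5, it contains all coefficients of $\hat f$ of degree less than $q^i$.

Compare coefficients of $z^{q^i}$ in (8), using $f\equiv z^q\bmod\mathfrak m_1$. This gives
$$u_i\equiv b_{i-1}+b_i\lambda^{q^i}\pmod{\mathfrak m_1J_i},\qquad t(u_i)\equiv\lambda b_i\pmod{J_i^2}.\tag{9}$$

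Let $s=\min_{1\le i\le n}\big(v(b_{i-1})-(n-i)\big)$. The term $i=n$ is zero, so $s\le0$. The first congruence in (9) gives $v(u_i-b_{i-1})\ge s+n-i+1$ for $1\le i<n$. If $s<0$, every term in the minimum would then be at least $s+1$, which is impossible. So $s=0$, and $b_{i-1}\sim u_i$ for $1\le i\le n$.

It follows that $\lambda=\pi/b_0\sim x_0$. Elements of $J_i^2$ have valuation at least $2(n-i)>n-i$. So the second congruence in (9) gives $t(u_i)\sim x_0u_{i+1}=\Pi(u_i)$. Thus $t$ and $\lambda$ define an element of $\mathcal G\Pi$, and it satisfies (6). ∎

**Proposition 7.** *Every geometric pair satisfies $(\psi^{n-1}_*f)\circ\dots\circ(\psi_*f)\circ f=[\pi]_G$. In particular, its defect is zero.*

*Proof.* Let $S\subset K$ be the ring generated by $\psi^j(A_1)$ for $0\le j<n$. The ring $\psi^j(A_1)$ is finite over $\psi^j(A)$, and $\psi^j(A)\subset\psi^{j-1}(A_1)$. So $S$ is a domain finite over $A$, and hence it is complete local. Its residue field is $\mathbb F_q$, because it is generated over $A$ by elements of positive valuation.

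Call the composite in the statement $F$. It is a homomorphism $G\to\psi^n_*G$ over $S$, and it reduces to $z^{q^n}$.

For a series $\varphi=\sum_{k\ge1}\varphi_kz^k$ over $S$ and $s>0$, put $\nu_\varphi(s)=\min_k(v(\varphi_k)+ks)$. Extend $v$ to an algebraic closure of $\operatorname{Frac}K$. The theory of Newton polygons gives $\nu_{\varphi\circ\varphi'}=\nu_\varphi\circ\nu_{\varphi'}$. It also shows that the valuations of the nonzero roots of $\varphi$ in the open unit disc are the break points of $\nu_\varphi$.

We have $\nu_f=\phi$, where $\phi(s)=\min(s+1,qs)$. Since $\psi$ is an isometry, $\nu_F=\phi^n$. Here powers of $\phi$ denote iterates.

For the same reason, the series $[\pi]$ of $G$ and of $\psi_*G$ have the same function $\kappa=\nu_{[\pi]}$. Hence $\kappa$ commutes with $\phi$. For large $s$ we have $\kappa(s)=s+n=\phi^n(s)$. So for any $s>0$ and large $k$,
$$\phi^k\kappa(s)=\kappa\phi^k(s)=\phi^{k+n}(s).$$
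As $\phi$ is injective, $\kappa=\phi^n$.

The break points of $\phi^n$ are $q^{-j}/(q-1)$ for $0\le j<n$. So each root $z$ of $F$ satisfies
$$v([\pi](z))\ge\phi^n\Big(\frac{q^{1-n}}{q-1}\Big)=\frac q{q-1}>\frac1{q-1}.$$
But $[\pi](z)$ is again a root of $F$. Therefore $[\pi](z)=0$.

The homomorphisms $F$ and $[\pi]$ have nonzero derivative at the origin, so each has $q^n$ simple roots. They therefore have the same Weierstrass polynomial. By (F2), $F=\iota\circ[\pi]$ for an isomorphism $\iota:G\to\psi^n_*G$ that reduces to the identity. The uniqueness in (F1) forces $\iota(z)=z$. So $F=[\pi]$. Taking derivatives at zero gives $\prod_{j<n}\psi^j(\lambda)=\pi$. ∎

## 4. Proofs of Theorems A and B

Fix a geometric pair $\psi^\circ$, using Proposition 6. Its defect is zero by Proposition 7.

**Proof of Theorem A.** Necessity is Proposition 7.

Conversely, suppose $\delta(\psi)=0$. By Proposition 4, $\psi=\gamma^{-1}\psi^\circ\gamma$ for some $\gamma\in\mathcal H$. Write $\gamma e=\varepsilon e$, and let $G$ and $f$ realize $\psi^\circ$. Replace $G$ by the universal deformation $\gamma^{-1}_*\big(\varepsilon^{-1}G(\varepsilon y,\varepsilon z)\big)$.

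For this deformation the ring $A_1$ is $\gamma^{-1}(A[\lambda^\circ])$, and the map $t$ is $\psi|_A$. The universal isogeny is $\gamma^{-1}_*\big(\psi^\circ(\varepsilon)^{-1}f(\varepsilon z)\big)$. By Lemma 1, its derivative at zero is $\lambda$. This derivative generates $A_1$, as noted in §3. So $\psi$ is geometric. ∎

**Proof of Theorem B.** Suppose $v(\delta(\psi))\ge d$, as is true for $d=1$. By Proposition 4, some $\mathcal H$-conjugate $\psi'$ of $\psi$ satisfies $\psi'\equiv_d\psi^\circ$. By Lemma 2(d), the elements $\delta(\psi)e$ and $\delta(\psi')e$ have the same class in degree $d$. By Lemma 2(a,b), applied to $\psi^\circ$ and $\psi'$, this class lies in $\sum_jW_j$.

The $W_j$ are spanned by monomials. So each monomial $x^ae$ of the class lies in some $W_{n-i}$ with $1\le i\le n$. Since
$$\Pi^{i-n}(x^ae)=u_i\,\Pi^i(x^a)\,e,$$
this says exactly that $u_i\,\Pi^i(x^a)\in R$.

By Lemma 2(a,b), the prescribed subtractions cancel the degree $d$ part of $\delta$. They change $r_i$ only by terms of valuation $n-i+d$. So the $r_i$ converge, and the limit has defect zero. By Theorem A, it is geometric. ∎

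### Reading off the presentation

Let $(\psi,\lambda)$ be geometric. The elements $\lambda,u_1,\dots,u_{n-1}$ generate the maximal ideal of $A_1$, and their initial forms are algebraically independent. So each element of $A_1$ is uniquely a power series in them with Teichmüller coefficients. One finds this series by repeatedly subtracting leading terms.

Applied to $\psi(u_i)$, this gives the total power operation as a power series. Applied to $\pi$, it gives $\pi=\Theta(\lambda,u)$, and then
$$A_1=A[[\alpha]]/(\pi-\Theta(\alpha,u)).$$
Indeed, the right side is a regular local ring of dimension $n$ that surjects onto $A_1$.

Now let $\mathcal O=\mathbb Z_p$. We use the following results.

**(F3)** The local ring $A_m$ is free over $A$. Its rank is the number of subgroups of order $p^m$ in $(\mathbb Q_p/\mathbb Z_p)^n$ [S1]. The Dyer–Lashof algebra is $\Gamma=\bigoplus_m\operatorname{Hom}_A(A_m,A)$, with product dual to composition of isogenies [R2]. It is generated in degree 1, with relations in degree 2 [R4].

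Let $t_m:A\to A_m$ classify the target of the universal isogeny. The next lemma is standard.

**Lemma 8.** *The $A$-algebra $A_m$ is generated by the elements $t_m(u_i)$.*

*Proof.* A subgroup of order $p^m$ is the kernel of a lift of $z^{p^m}$. By (F1), this lift is determined by its source and target. So $\operatorname{Spf}A_m\to\operatorname{Spf}(A\hat\otimes A)$ is injective on tangent vectors, and $A\hat\otimes A\to A_m$ is surjective. As $A_m$ is finite over $A$, the claim follows. ∎

So a geometric pair determines $\Gamma$ at every height, as follows.

* The generators are dual to the basis of $A_1$ given by powers of $\lambda$.
* The commutation relations are the matrices of multiplication by the $\psi(u_i)$.
* The Adem relations form the annihilator of the $A$-subalgebra of $A_1\otimes_{t,A}A_1$ generated by the elements $1\otimes\psi(u_i)$.

### An example at height 3

Take $\mathcal O=\mathbb Z_p$, $\pi=p$ and $n=3$. The rank 3 Drinfeld module equations are
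$$b_1=u_2-\lambda^{p^2},\qquad b_0=u_1-b_1\lambda^p,\qquad \lambda b_0=p,$$
$$\psi(u_1)=b_0^p+\lambda b_1,\qquad \psi(u_2)=b_1^p+\lambda.$$
The solution $\lambda\sim x_0$, found by iteration, defines a Frobenius pair. We compute its defect.

By iteration, choose $\xi_j\sim x_j$ with $\xi_0=\lambda$, $\xi_1\xi_2=b_0$ and $\xi_2+\xi_1^p=b_1$. Let $\rho\in\mathcal G\Pi$ permute the $\xi_j$ cyclically, with $\rho e=e/\xi_0$. Then $\delta(\rho)=0$ and $\rho(u_1)=\psi(u_1)$, while
$$\psi(u_2)-\rho(u_2)=(\xi_2+\xi_1^p)^p-\xi_2^p-\xi_1^{p^2}\sim p\,x_1^px_2^{p-1}.$$
Lemma 2(b) gives $\delta(\psi)\sim x_1^{p+1}x_2^p$.

So, in contrast to height 2, the Drinfeld equations are not exact. By Theorem B they satisfy $\psi\equiv_{2p+1}\psi'$ for a geometric pair $\psi'$. The first correction subtracts $p^pu_1^{1-p}u_2^{p+1}$ from $r_1$.

## 5. Height 2

**Proof of Theorem C.** Embed $B$ in $R$ by $x=x_0=\pi/u_1$ and $y=x_1=u_1$. Then $\Pi$ restricts to $b\mapsto\tilde b$, and $xB\subset\pi R$.

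Since $h\in R$ and $h\sim u_1$, the substitution $\theta:u_1\mapsto h$ is an automorphism of $K$ and of $R$. Put
$$\psi=\theta^{-1}\Pi\theta,\qquad \lambda=\theta^{-1}(x).$$
Then $\lambda\in\pi R$, and $\psi(u_1)-u_1^q=\theta^{-1}(\tilde h-h^q)\in\pi R$. So $(\psi,\lambda)$ is a Frobenius pair by (6). Moreover $\lambda\psi(\lambda)=\theta^{-1}(xy)=\pi$. By Theorem A, the pair is geometric.

The ring $A[\lambda]$ consists of the Teichmüller power series in $\lambda$ and $u_1$. So $\theta$ carries it onto the set of such series in $x$ and $h$. This set is $B$, because $(x,h)$ is the maximal ideal of $B$. This proves the main assertion.

For part 1, take $h=y+P(x)$ and $\alpha=x$. Since $\pi=xy$, both hypotheses on $h$ hold. We have $\alpha P(\alpha)-h\alpha+\pi=0$. This relation presents $A_1$, because $\alpha$ generates $A_1$ and the rank is $q+1$. Finally, $\tilde h=x+P(y)$ and $y=h-P(\alpha)$.

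For part 2, write $\Xi=(X-Y^q)(Y-X^q)-\pi U$. The series $U$ is symmetric with constant term 1. As $q$ is odd, it has a symmetric square root $V$ with constant term 1. Put
$$x=(Y-X^q)/V,\qquad y=(X-Y^q)/V.$$
These are coordinates on $\mathcal O[[X,Y]]$. They are exchanged by $X\leftrightarrow Y$, and $\Xi=U\cdot(xy-\pi)$. So $\mathcal O[[X,Y]]/(\Xi)=B$, and $h=X$ satisfies both hypotheses. ∎

From now on $h=y+x^q$. Proposition 7 gives $\tilde f\circ f=[\pi]$. Hence:

$(*)$ If an isogeny with kernel $H$ has parameter $\alpha=x$, then the isogeny out of $G/H$ with kernel $G[\pi]/H$ has parameter $\alpha=y$.

**Proof of Theorem D, part 1.** By Lemma 8 and (F3), $A_m=A[Y]/(\chi_m)$, where $\chi_m$ is the characteristic polynomial of $t_m(h)$. Over an algebraic closure of $\operatorname{Frac}A$, the subgroups of order $p^m$ give distinct points of $A_m$. Their number equals the rank. So
$$\chi_m=\prod_{|H|=p^m}\big(Y-h(G/H)\big).$$
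We show that $\chi_m=\Phi_m$. This is clear for $m=0$.

For $m=1$, put $X=y+x^p$, $Y=x+y^p$, $a=x^{p+1}$ and $b=y^{p+1}$. Then $ab=\pi^{p+1}$ and $a+b=XY-\pi-\pi^p$. Hence $s_j=a^j+b^j$. Since $xX=\pi+a$,
$$X^{p+1}=\frac{(\pi+a)^{p+1}}a=b+\sum_{j=0}^p\binom{p+1}{j+1}\pi^{p-j}a^j.$$
Adding the symmetric identity for $Y$ gives $\Phi_1(X,Y)=0$. As $\Phi_1$ is monic of degree $p+1$ in $Y$, it equals $\chi_1$.

For $m\geq1$, the resultant $\operatorname{Res}_Z(\chi_m(X,Z),\Phi_1(Z,Y))$ is the product of $Y-h(G/H')$ over all pairs $H\subset H'$ of orders $p^m$ and $p^{m+1}$. A cyclic $H'$ occurs once, and a noncyclic $H'$ occurs $p+1$ times.

The noncyclic subgroups are exactly $H'=[\pi]^{-1}H''$ with $|H''|=p^{m-1}$. For these, $h(G/H')=h(G/H'')$, because $[\pi]$ lifts $z^{p^2}$. So the resultant equals $\chi_{m+1}\chi_{m-1}^p$. By induction, $\chi_{m+1}=\Phi_{m+1}$. Its coefficients lie in $\mathbb Z[\pi][X]$, because we divide by a polynomial that is monic in $Y$. ∎

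**Proof of Theorem D, part 2.** We have $T_1=B$. Eliminating $y_{i+1}$ gives
$$T_{i+1}=T_i[[x_{i+1}]]/(x_{i+1}S_i-x_i).$$
This relation is a distinguished polynomial of degree $q$ in $x_{i+1}$. So $T_m$ is finite free over $A$, and it has dimension 2.

The relations put $\pi$, the $x_i$ with $i<m$, and the $y_i$ with $i>1$ in the square of the maximal ideal. So $y_1$ and $x_m$ generate the maximal ideal, and $T_m$ is regular.

The relations also imply $x_iy_i=\pi$ and $y_{i+1}+x_{i+1}^q=x_i+y_i^q$. By Theorem C, $T_m$ therefore carries a chain of $m$ isogenies starting at $G$, with parameters $x_1,\dots,x_m$. As polynomials in $x_{i+1}$ over $T_i$, we have
$$x_{i+1}^{q+1}-(x_i+y_i^q)x_{i+1}+\pi=(x_{i+1}-y_i)(x_{i+1}S_i-x_i).$$

At a geometric generic point, the roots of the left side correspond to the $q+1$ submodules of order $q$ in the target of the $i$-th isogeny. In particular the roots are distinct. By $(*)$, the root $y_i$ is the one for which the two consecutive isogenies compose to $[\pi]$.

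So the geometric generic points of $T_m$ are the chains in which this never happens. These are the paths of length $m$ without backtracking in the tree of lattices in the rational Tate module. They correspond, Galois-equivariantly, to submodules isomorphic to $\mathcal O/\pi^m$. Since $T_m$ is normal and finite over $A$, it is the stated normalization. ∎

**Proof of Theorem E.** Let $Q_0,\dots,Q_p$ be dual to $1,\alpha,\dots,\alpha^p$. The total operation is then $z\mapsto\sum_jQ_j(z)\alpha^j$.

Put $\beta=h-\alpha^p$, so that $\alpha\beta=\pi$ and $t(h)=\alpha+\beta^p$. For $r<p$ we have $\beta^{r+1}=h\beta^r-\pi^r\alpha^{p-r}$. By induction,
$$\beta^r=h^r-\sum_{k=p-r+1}^p\pi^{p-k}h^{r+k-p-1}\alpha^k\qquad(0\le r\le p).\tag{10}$$

The total operation is multiplicative, so
$$\sum_kQ_k(hz)\alpha^k=\sum_jQ_j(z)\big(\alpha^{j+1}+\pi^j\beta^{p-j}\big).$$
Substituting (10) and $\alpha^{p+1}=h\alpha-\pi$ gives the commutation relations. The Cartan formulas follow in the same way from $\alpha^{p+r}=h\alpha^r-\pi\alpha^{r-1}$, for $1\le r\le p$.

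For the Adem relations we use the argument of [R1], which is credited there to Kuhn. The functional $Q_iQ_j$ on $A_2$ extracts the coefficient of $\alpha^i\otimes\alpha^j$ after applying $A_2\to A_1\otimes_{t,A}A_1$. Follow this map by the map to $A_1$ that sends $\alpha^i\otimes\alpha^j$ to $\alpha^i\beta^j$. By $(*)$, the composite classifies $G[p]$, so it takes values in $A$.

Hence, for $1\le k\le p$, the coefficient of $\alpha^k$ vanishes in
$$\sum_{i,j}\alpha^i\beta^j\,Q_iQ_j=\sum_{i>j}\pi^j\alpha^{i-j}Q_iQ_j+\sum_{i\le j}\pi^i\beta^{j-i}Q_iQ_j.$$
By (10), these are the stated relations.

They express $Q_1Q_0,\dots,Q_pQ_0$ in terms of the other $p^2+p+1$ products. By (F3), the degree 2 part of $\Gamma$ is spanned by the products and is free of rank $p^2+p+1$. So there are no further quadratic relations. Since $\Gamma$ is quadratic, the presentation is complete. ∎

## References

[AHS] M. Ando, M. Hopkins, N. Strickland, *The sigma orientation is an $H_\infty$ map*, Amer. J. Math. 126 (2004).

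[BS] T. Barthel, N. Stapleton, *The character of the total power operation*, Geom. Topol. 21 (2017).

[DR] P. Deligne, M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349 (1973).

[Dr] V. Drinfeld, *Elliptic modules*, Mat. Sb. 94 (1974).

[El] N. Elkies, *Explicit towers of Drinfeld modular curves*, Progr. Math. 202 (2001).

[GH] B. Gross, M. Hopkins, *Equivariant vector bundles on the Lubin–Tate moduli space*, Contemp. Math. 158 (1994).

[KM] N. Katz, B. Mazur, *Arithmetic moduli of elliptic curves*, Ann. of Math. Stud. 108 (1985).

[Li] C. Li, *Level structures and cyclic power operations on the homology of $\mathbb E_\infty$ spaces*, arXiv:2607.18670.

[Lu] J. Lubin, *Finite subgroups and isogenies of one-parameter formal Lie groups*, Ann. of Math. 85 (1967).

[LT1] J. Lubin, J. Tate, *Formal complex multiplication in local fields*, Ann. of Math. 81 (1965).

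[LT2] J. Lubin, J. Tate, *Formal moduli for one-parameter formal Lie groups*, Bull. Soc. Math. France 94 (1966).

[R1] C. Rezk, *Power operations for Morava E-theory of height 2 at the prime 2*, arXiv:0812.1320.

[R2] C. Rezk, *The congruence criterion for power operations in Morava E-theory*, Homology Homotopy Appl. 11 (2009).

[R3] C. Rezk, *Modular isogeny complexes*, Algebr. Geom. Topol. 12 (2012).

[R4] C. Rezk, *Rings of power operations for Morava E-theories are Koszul*, arXiv:1204.4831.

[S1] N. Strickland, *Finite subgroups of formal groups*, J. Pure Appl. Algebra 121 (1997).

[S2] N. Strickland, *Morava E-theory of symmetric groups*, Topology 37 (1998).

[W] Y. Wu, *Power operations on $K(n-1)$-localized Morava E-theory at height $n$*, arXiv:2504.07874.

[Z1] Y. Zhu, *The power operation structure on Morava E-theory of height 2 at the prime 3*, Algebr. Geom. Topol. 14 (2014).

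[Z2] Y. Zhu, *Semistable models for modular curves and power operations for Morava E-theories of height 2*, arXiv:1508.03358.
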